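\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb F}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Hyp}{\mathbf H}
\newcommand{\Par}{\mathcal P}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\thin}{M_{\mathrm{thin}}}
\newcommand{\cusp}{M_{\mathrm{cusp}}}

\begin{document}
\title[Rigidity of the critical exponent]{Rigidity of the critical exponent in complex and quaternionic hyperbolic spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a torsion-free discrete subgroup of $PU(n,1)$ or $PSp(n,1)$, $n\geq2$, and put $d=2$ or $d=4$ accordingly. Suppose that the homology of $\Gamma$ relative to its parabolic subgroups is nonzero, for some coefficients, in a degree $k>(d-1)n$. We prove that the critical exponent of $\Gamma$ is at least $k+d-2$. Equality holds exactly when $\Gamma$ acts as a lattice on a complex, respectively quaternionic, subspace of real dimension $k$. The group is not assumed to be geometrically finite or finitely generated. We derive consequences for the dimension of limit sets and for actions of lattices on contractible complexes.
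\end{abstract}
\maketitle

\section{Introduction}

In \cite{bcg}, G.~Besson, G.~Courtois and S.~Gallot, extending work of Y.~Shalom \cite{sh}, measured the size of a subgroup $C$ over which the fundamental group of a closed $n$-manifold of curvature at most $-1$ splits. The size of a discrete group $\Gamma$ is understood as its critical exponent
$$
\delta(\Gamma)=\inf\Big\{s>0 \ :\ \sum_{\gamma\in\Gamma}e^{-s\dist(x,\gamma x)}<\infty\Big\}.
$$
They showed that $\delta(C)\geq n-2$, and that equality forces $C$ to be a lattice in a totally geodesic real hyperbolic hypersurface. The inequality comes from a homology class of $C$ of degree $n-1$, and M.~Kapovich found that there is such an inequality in every degree. Throughout, $\Par$ denotes a set of representatives of the conjugacy classes of maximal parabolic subgroups of $\Gamma$.

\begin{theorem}[\cite{ka}]\label{kap}
Let $\Gamma$ be a torsion-free discrete group of isometries of $\Hyp^n_\R$. If $H_k(\Gamma,\Par;V)\neq0$ for some $k\geq3$ and some $\Gamma$-module $V$, then $\delta(\Gamma)\geq k-1$.
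\end{theorem}

Kapovich also proved that a geometrically finite group attaining this bound is a lattice in a copy of $\Hyp^k_\R$. This generalizes rigidity theorems of R.~Bowen \cite{bo} and C.~Yue \cite{yu}; see \cite{bk} for convex cocompact actions on $CAT(-1)$ spaces.

Now let $\F=\mathbb C$ or $\mathbb H$, let $d=\dim_\R\F$, and let $X=\Hyp^n_\F$, $n\geq2$, have curvature in $[-4,-1]$. We write $G$ for $PU(n,1)$ or $PSp(n,1)$. The basic examples of discrete subgroups of large homological dimension are the lattices of a subspace $\Hyp^m_\F\subset X$. They have relative homological dimension $k=dm$ and critical exponent $k+d-2$, which is larger than the bound of Theorem \ref{kap}.

The proofs in \cite{bcg} and \cite{ka} rest on a map which contracts $k$-dimensional volumes, and this method has been carried over to $X$. C.~Connell, B.~Farb and D.~B.~McReynolds \cite{cfm} obtain a lower bound smaller than $k+d-2$ in the degrees $dn-d<k<dn$. The natural flow of Connell, McReynolds and S.~Wang \cite{cmw} gives a bound in every degree, but for $k\leq dn-d$ this bound is still $k-1$. Our purpose is to show that the lattices of subspaces are the extremal groups, and the only ones.

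\begin{theorem}\label{main}
Let $\Gamma$ be a torsion-free discrete subgroup of $G$. Assume that $H_k(\Gamma,\Par;V)\neq0$ for some $\Gamma$-module $V$ and some $k>(d-1)n$. Then
$$
\delta(\Gamma)\geq k+d-2 .
$$
Equality holds if and only if $k=dm$ for an integer $m$ and $\Gamma$ preserves a totally geodesic copy of $\Hyp^m_\F$ on which it acts with finite covolume.
\end{theorem}

\begin{rem}
(i) For $\F=\mathbb C$ the theorem says that $\delta(\Gamma)\geq k$ in every degree above the middle one. This range is optimal, since a lattice of $SO(n,1)\subset PU(n,1)$ has $k=n$ and $\delta=n-1$. For $\F=\mathbb H$ it says that $\delta(\Gamma)\geq k+2$ when $k>3n$; we do not know whether this range is optimal. When $d$ does not divide $k$ the inequality is strict, and we do not determine the best constant.

(ii) The same threshold appears in two earlier results for $\F=\mathbb C$. G.~Carron and E.~Pedon \cite{cp} proved that $X/\Gamma$ has no $L^2$ harmonic $k$-form when $k>n$ and $\delta(\Gamma)<k$. M.~Gromov \cite{gr} compared topological and Hausdorff dimensions in contact manifolds, and in other Carnot--Carath\'eodory spaces, by intersecting with horizontal polyhedra. For convex cocompact groups, the inequality of Theorem \ref{main} can be deduced from his comparison. The new points are the inequality for arbitrary discrete groups and coefficients, and the equality case.
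\end{rem}

Without a finiteness assumption, the cohomological dimension $\operatorname{cd}(\Gamma)$ may exceed the homological one. It obeys the same inequality.

\begin{theorem}\label{cd}
Let $\Gamma$ be a torsion-free discrete subgroup of $G$ without parabolic elements. If $\operatorname{cd}(\Gamma)>(d-1)n$, then $\delta(\Gamma)\geq\operatorname{cd}(\Gamma)+d-2$.
\end{theorem}

In particular, a complex hyperbolic $n$-manifold without cusps and with $\delta<n+1$ has no cohomology above degree $n$, as if it were a Stein manifold. For convex cocompact groups, Theorem \ref{main} becomes the following analogue of Bowen's theorem. Hausdorff dimensions refer to the Carnot--Carath\'eodory distance on $\partial X$.

\begin{cor}\label{limit}
Let $\Lambda$ be the limit set of a convex cocompact subgroup of $G$. If $\dim_{\mathrm{top}}\Lambda\geq(d-1)n$, then $\dim_H\Lambda\geq\dim_{\mathrm{top}}\Lambda+d-1$. Equality holds if and only if $\Lambda$ is the boundary of a subspace $\Hyp^m_\F$.
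\end{cor}

An amalgamated product acts on a tree, and Shalom \cite{sh} proved that the amalgamated subgroup of a lattice of $PU(n,1)$ satisfies $\delta\geq2n-1$. Theorem \ref{main} allows us to replace the tree by a complex of higher dimension.

\begin{cor}\label{complex}
Let a torsion-free cocompact lattice of $G$ act cellularly on a contractible CW complex of dimension at most $n-1$. Then there is a cell $\sigma$ whose stabilizer $C$ either satisfies $\delta(C)>dn+d-2-\dim\sigma$, or acts cocompactly on a subspace $\Hyp^m_\F$ of real codimension $\dim\sigma$.
\end{cor}

Here is an outline of the proof of Theorem \ref{main}. Let $Q=dn+d-2$ be the volume entropy of $X$ and put $j=dn-k$, so that
$$
0\leq j\leq n-1,\qquad k+d-2=Q-j,\qquad Q-2j\geq2 .
$$
We leave the $k$-cycle where it is and push the $j$-dimensional polyhedra of $X$ away from it. A general polyhedron expands too fast when it is pushed towards $\partial X$. However, if $j\leq n-1$, it can first be replaced by a polyhedron whose faces lie in real hyperbolic subspaces, and these faces expand at the rate $e^{jt}$ only. We construct such a replacement explicitly, by successive orthogonal projections, and let it depend on independent random parameters. If $\delta(\Gamma)<Q-j$, a Poincar\'e series decreases in mean along each face, and the Lov\'asz local lemma makes it decrease along all faces at once. The cycle is then a boundary, which proves the inequality.

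If $\delta(\Gamma)=Q-j$, the deformation still works in dimension $j-1$. It shows that a family of real $j$-spheres of $\partial X$ of positive measure meets the lifted cycle at infinity in a topologically essential way. We compare the distribution of the intersection points with the Patterson--Sullivan measure and deduce that $\Gamma$ is geometrically finite. This step plays the role of the convex cocompactness in \cite{bcg}.

A counting argument then shows that almost every real $j$-sphere meets the limit set in at most two points. On the other hand, if $\Gamma$ is Zariski dense and $j\geq1$, the frame flow carries an essential intersection to almost every point and direction of the limit set. This produces an open set of real spheres with three intersection points, a contradiction. Hence $\Gamma$ preserves a smaller subspace, in which we finally have $j=0$.

\section{Essential cycles}\label{s2}

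We write $M=X/\Gamma$, an orientable manifold, and $\delta=\delta(\Gamma)$. The limit set is $\Lambda$. The letters $c$ and $C$ denote positive constants whose value may change from line to line.

We first recall horospherical coordinates, see \cite{go}, \cite{kp}. Fix $p\in\partial X$. The Heisenberg group $N=\F^{n-1}\oplus\im\F$, with neutral element $e$ and product
$$(z,v)(z',v')=(z+z',\,v+v'+2\im\langle z,z'\rangle),$$
is identified with $\partial X-\{p\}$. Its Cygan distance $\rho$ is the left invariant distance with $\rho(e,(z,v))=(|z|^4+|v|^2)^{1/4}$. The balls of $\rho$ are denoted by $B(\xi,r)$. The Haar measure is bi-invariant and gives them measure $r^Q$. We identify $X$ with $N\times\R$ in such a way that $t\mapsto(\xi,t)$ is the unit speed geodesic from $p$ to $\xi$, and we put $o=(e,0)$. We use three facts.

\medskip
(H1) The maps $(\xi,t)\mapsto(\eta\cdot D_s\xi,\,t+s)$, where $D_s(z,v)=(e^{-s}z,e^{-2s}v)$, form a subgroup $NA$ of $G$ which is simply transitive on $X$ and acts on $N$ by affine maps. The volume of $X$ is a multiple of $e^{Qt}d\xi\,dt$. Two points $(\xi,t)$ and $(\xi',t)$ are at bounded distance if and only if $e^t\rho(\xi,\xi')$ is bounded.

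(H2) Let $b_\eta$ be the Busemann function of $\eta\in\partial X$ with $b_\eta(o)=0$. Then $e^{-b_p(\xi,t)}=e^{-t}$, and for $\eta\in N$ we have, up to bounded factors,
$$
e^{-b_\eta(\xi,t)}\asymp\frac{e^{-t}\,\big(1+\rho(e,\eta)^2\big)}{e^{-2t}+\rho(\xi,\eta)^2}.
$$

(H3) View $X$ as the set of negative lines in $\F^{n,1}$. A real linear subspace of $\F^{n,1}$ of dimension $i+2$, which contains a negative vector and on which the hermitian form is real, defines a totally geodesic copy of $\Hyp^{i+1}_\R$. We call its boundary a \emph{real $i$-sphere}. The real $i$-spheres through $p$ are, after removal of $p$, the left cosets of the real $i$-dimensional subspaces of $\F^{n-1}$ on which the hermitian product is real. We call these cosets \emph{horizontal $i$-planes}. They are affine subspaces of $N$, and $\rho$ is euclidean on them. For $1\leq i\leq n-1$, the group $G$ is transitive on real $i$-spheres with two distinct marked points.

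\medskip
Let $\thin$ be the open thin part of $M$ for a constant smaller than the Margulis constant, see \cite{bow}. It is a disjoint union of tubes, which are homotopy circles, and of cusps, which are classifying spaces for the groups $P\in\Par$. Each cusp is mapped into itself by the flow along the geodesics converging to its parabolic point. Let $\cusp$ be the union of the cusps. As $k\geq3$, we have
$$
H_k(\Gamma,\Par;V)=H_k(M,\cusp;V)=H_k(M,\thin;V).
$$
We fix a smooth triangulation of $M$ whose simplices have diameter at most $1$. In the next two lemmas, $\Gamma$, $V$ and $k$ are as in Theorem \ref{main}.

\begin{lemma}\label{cycle}
There are a subcomplex $K\subset M$ and a class $\kappa\in H^j(M,M-K;V)$ with the following properties.

(i) The set $K$ lies within bounded distance of the union of a point and of finitely many geodesic rays, each going out a cusp whose group $P$ satisfies $H_{k-1}(P;V)\neq0$. Every closed $R$-neighbourhood of $K$ has finite volume and meets $M-\cusp$ in a compact set.

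(ii) If $K'\supset K$ is a subcomplex and $K'-\thin$ is compact, the image of $\kappa$ in $H^j(M,M-K';V)$ is nonzero.
\end{lemma}

\begin{proof}
Represent a nonzero class $\zeta\in H_k(M,\cusp;V)$ by a finite chain. In each cusp with $H_{k-1}(P;V)=0$, fill in its boundary. In the remaining cusps, add the trace of its boundary under the flow towards the parabolic point. We obtain a locally finite cycle $z$. Let $K$ be the union of the closed simplices meeting its support. For every subcomplex $K'$, Poincar\'e duality identifies the locally finite homology $H_k^{lf}(K';V)$ with $H^j(M,M-K';V)$, compatibly with inclusions. Let $\kappa$ correspond to $z$.

In coordinates centered at a parabolic point, a parabolic element $\pi$ satisfies $\rho(e,\pi^le)\leq C|l|$. So at least $ce^{s}$ of its powers move $(e,-s)$ by a bounded amount, and the ball of radius $R$ around this point projects to a set of volume at most $C_Re^{-s}$. For large $s$ this set lies in $\cusp$. This proves (i).

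In case (ii), a locally finite chain of $K'$ has only finitely many simplices which are not contained in $\thin$. Discarding the others defines a map $H^{lf}_k(K';V)\to H_k(M,\thin;V)$, which sends $z$ to $\zeta\neq0$.
\end{proof}

If $j=0$, then $H^0(M,M-K;V)\neq0$. Thus $K=M$, the group $\Gamma$ is a lattice, and $\delta=Q$. So Theorem \ref{main} holds for $j=0$.

\begin{lemma}\label{bigcusp}
Let $P\in\Par$ satisfy $H_{k-1}(P;V)\neq0$, and take for $p$ its fixed point. Then for $R\geq1$ there are at least $cR^{Q-j}$ elements $\pi\in P$ with $\rho(e,\pi e)\leq R$.
\end{lemma}

\begin{proof}
The group $P$ acts freely, properly and isometrically on $(N,\rho)$. By the Bieberbach theorem for nilpotent groups \cite{ax}, it acts cocompactly on a left coset of a connected subgroup $N_P\subset N$. Hence $\dim N_P\geq k-1\geq(d-1)n$.

Suppose that $N_P$ does not contain $\im\F$. Choose a nonzero linear form $\ell$ on $\im\F$ vanishing on $N_P\cap\im\F$, hence on the commutators of $N_P$. The projection of $N_P$ to $\F^{n-1}$ is isotropic for the symplectic form $\ell(\im\langle\cdot,\cdot\rangle)$. So $\dim N_P\leq d(n-1)/2+d-2<(d-1)n$, which is impossible. Thus $N_P\supset\im\F$, and the balls of radius $R$ in $N_P$ have Haar measure proportional to $R^q$, with $q=\dim N_P+d-1\geq Q-j$. The lemma follows by cocompactness.
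\end{proof}

\section{Mean value inequalities}

In this section we introduce the functions which will measure how far a point is from the cycle.

\begin{definition}
Let $a>Q/2$. An \emph{$a$-potential} is a function $u:X\to(0,\infty)$ such that, for some constant $C_0$ and all $x,y\in X$, $t\geq0$,
\begin{gather}
u(y)\leq e^{a\dist(x,y)}u(x),\label{p1}\\
\int_{\dist(x,y)\leq t}u(y)\,dy\leq C_0\,e^{at}u(x).\label{p2}
\end{gather}
\end{definition}

These conditions, with the same constants, are preserved by isometries of $X$.

\begin{lemma}\label{examples}
For $a>Q/2$, the functions $e^{-a\dist(\cdot,z)}$, $z\in X$, and $e^{-ab_\eta}$, $\eta\in\partial X$, are $a$-potentials with a common constant $C_0$. So are their convergent integrals against nonzero positive measures.
\end{lemma}

\begin{proof}
It suffices to check \eqref{p2} for $e^{-a\dist(\cdot,z)}$. For integers $0\leq i\leq l$, consider the points $y$ for which $\dist(x,y)$ has integer part $l$ and the Gromov product $(y|z)_x$ has integer part $i$. Since triangles are thin, they lie within distance $l-i+C$ of the point of $[x,z]$ at distance $i$ from $x$. So they fill a volume at most $Ce^{Q(l-i)}$. They satisfy $\dist(y,z)\geq\dist(x,z)+l-2i-2$. Their contribution to the integral is therefore at most $Ce^{al}e^{-(2a-Q)(l-i)}e^{-a\dist(x,z)}$, and we sum over $i\leq l\leq t$.
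\end{proof}

Let $K\subset M$ be a nonempty closed set whose $1$-neighbourhood $K_1$ has finite volume. Denote by $\tilde K$ and $\tilde K_1$ the preimages in $X$. For $a>\max(\delta,Q/2)$ we define the $\Gamma$-invariant function
\begin{equation}\label{u}
u(x)=\int_{\tilde K_1}e^{-a\dist(x,y)}\,dy .
\end{equation}

\begin{lemma}\label{pot}
The function $u$ is an $a$-potential, and $\inf_Ku>0$. It tends to $0$ at infinity in $M-\thin$.
\end{lemma}

\begin{proof}
Choose $a'$ with $\max(\delta,Q/2)<a'<a$. The series $w=\sum_\gamma e^{-a'\dist(\cdot,\gamma o)}$ is a $\Gamma$-invariant $a'$-potential. By \eqref{p2} we have $\int_Xe^{-a\dist(x,y)}w(y)dy\leq Cw(x)$. By the Schur test, convolution with $e^{-a\dist}$ is bounded on $L^2(M)$, so $u\in L^2(M)$. In particular $u$ is finite at one point, hence everywhere, and Lemma \ref{examples} applies. The lower bound on $K$ is clear. The last assertion follows from $u\in L^2(M)$, from \eqref{p1} and from the lower bound on the injectivity radius.
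\end{proof}

\begin{lemma}\label{mean}
Let $u$ be an $a$-potential and $i$ an integer with $\varepsilon:=(Q-a-i)/2>0$. If $\Sigma\subset B(e,R)$ lies in a horizontal plane of dimension at most $i$, then
$$
\int_{B(e,R)}\ \sup_{t\geq0}\ \sup_{\xi\in\Sigma}\ e^{\varepsilon t}\,u(m\xi,t)\ dm\leq C\,u(o),
$$
where $C$ depends only on $X$, $a$, $i$, $C_0$ and $R$.
\end{lemma}

\begin{proof}
Fix an integer $t\geq0$. By (H1), \eqref{p1} and \eqref{p2},
$$
\int_{B(e,2R)}u(\xi,t)\,d\xi\leq Ce^{-Qt}\int_{\dist(o,y)\leq t+C}u(y)\,dy\leq Ce^{(a-Q)t}u(o).
$$
Cover $\Sigma$ by at most $Ce^{it}$ balls $B(\xi_l,e^{-t})$ with $\xi_l\in\Sigma$. By \eqref{p1}, we have $\sup_{\xi\in\Sigma}u(m\xi,t)\leq C\sum_lu(m\xi_l,t)$. Since the Haar measure is right invariant, the integral of this sum over $m\in B(e,R)$ is at most $Ce^{-2\varepsilon t}u(o)$. Multiply by $e^{\varepsilon t}$ and sum over $t$. The other values of $t$ are controlled by \eqref{p1}.
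\end{proof}

\section{Horizontal polyhedra in $\partial X$}

We now deform the polyhedra of dimension at most $n-1$ so that a given potential decreases along them. Approximation by horizontal polyhedra is an idea of Gromov \cite{gr}, used for filling inequalities by R.~Young \cite{yo}. We need a random version with independence properties, and we construct it directly.

Choose a basis $\epsilon_0,\dots,\epsilon_n$ of $\F^{n,1}$ with Gram matrix $\operatorname{diag}(-1,1,\dots,1)$, such that $\epsilon_0$ represents $o$ and $\mathbf p=\sqrt n\,\epsilon_0+\epsilon_1+\dots+\epsilon_n$ represents $p$. We lift $NA$ to a group of linear isometries which multiply $\mathbf p$ by positive real numbers; then $N$ fixes $\mathbf p$. For a nonempty set $I\subset\{1,\dots,n\}$, the orthogonal projection of $\mathbf p$ onto $\{\epsilon_i:i\in I\}^\perp$ has square $-|I|<0$. By continuity, the identity has a compact neighbourhood $\mathcal O$ in $NA$ with the following property. For all $I$ and all $g_i\in\mathcal O$, $i\in I$, the vectors $g_i\epsilon_i$ have positive definite Gram matrix, and the projection of $\mathbf p$ onto their orthogonal complement represents a point of $X$ at bounded distance from $o$.

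Lift a fine triangulation of a compact manifold covered by $X$, and let $\mathcal Z$ be the barycentric subdivision of its $(n-1)$-skeleton. The complex $\mathcal Z$ has bounded degrees. A vertex $\alpha$ of $\mathcal Z$ is the barycenter of a simplex, and we let $c(\alpha)\in\{1,\dots,n\}$ be the number of vertices of that simplex. The function $c$ is injective on each simplex of $\mathcal Z$. Let $g_\alpha\in NA$ send $o$ to $\alpha$. We choose the triangulation fine enough, and a ball $B_0\subset N$ around $e$ small enough, that $g_\beta^{-1}g_\alpha B_0\subset\mathcal O$ whenever $\alpha$ and $\beta$ belong to a common simplex.

For a finite subcomplex $Z\subset\mathcal Z$, let $\omega=(\omega_\alpha)$ be a family of independent random variables, uniformly distributed in $B_0$ and indexed by the vertices of $Z$.

\begin{lemma}\label{approx}
There are constants $R$ and $C$, independent of $Z$, and continuous maps $h_\omega:Z\to N$ with the following properties.

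(i) Each $i$-simplex of the barycentric subdivision of $Z$ is mapped affinely into a horizontal plane of dimension at most $i$.

(ii) The restriction of $h_\omega$ to a simplex $\sigma$ of $Z$ depends only on the $\omega_\alpha$ with $\alpha\in\sigma$, and depends continuously on them.

(iii) Let $\beta$ be a vertex of $\sigma$ and $\bar h_\omega=g_\beta^{-1}\circ h_\omega|_\sigma$. Then $\bar h_\omega(\sigma)\subset B(e,R)$, and every nonnegative Borel function $\Phi$ on $C^0(\sigma,N)$ satisfies
$$
\mathbb E\,\Phi(\bar h_\omega)\leq C\sup_\omega\int_{B(e,R)}\Phi(m\bar h_\omega)\,dm .
$$
\end{lemma}

\begin{proof}
Put $w_\alpha=g_\alpha\omega_\alpha\epsilon_{c(\alpha)}$. For a simplex $\tau$ of $Z$, let $\mathbf p_\tau$ be the orthogonal projection of $\mathbf p$ onto $\{w_\alpha:\alpha\in\tau\}^\perp$. Applying $g_\beta^{-1}$ for a vertex $\beta$ of $\tau$, we see from the choice of $\mathcal O$ that $\mathbf p_\tau$ represents a point $(\xi_\tau,t_\tau)\in X$ at bounded distance from $\tau$. Define $h_\omega$ by sending the barycenter of $\tau$ to $\xi_\tau$ and extending affinely on the barycentric subdivision. Property (ii) is clear.

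If $\tau\subset\tau'$, then $\mathbf p_{\tau'}$ is the projection of both $\mathbf p$ and $\mathbf p_\tau$ onto the smaller subspace. Therefore
$$
\langle\mathbf p_\tau,\mathbf p_{\tau'}\rangle=\langle\mathbf p,\mathbf p_{\tau'}\rangle=\langle\mathbf p_{\tau'},\mathbf p_{\tau'}\rangle\in\R .
$$
So for a chain $\tau_0\subset\dots\subset\tau_i$, the hermitian form is real on the real span of $\mathbf p,\mathbf p_{\tau_0},\dots,\mathbf p_{\tau_i}$. The corresponding real hyperbolic subspace contains the geodesics from $p$ to the points $\xi_{\tau_l}$. By (H3) these points lie in a horizontal plane of dimension at most $i$. This proves (i).

The construction is equivariant under $NA$. So $\bar h_\omega$ is obtained in the same way from the vectors $g_\beta^{-1}w_\alpha=n_\alpha g'_\alpha\epsilon_{c(\alpha)}$, where $g'_\alpha=g_\beta^{-1}g_\alpha\in\mathcal O$ and $n_\alpha=g'_\alpha\omega_\alpha g'^{-1}_\alpha$. In particular its image is uniformly bounded. The variables $n_\alpha\in N$ are independent, with uniformly bounded densities and supports. Multiplying all of them on the left by $m$ multiplies $\bar h_\omega$ by $m$. Take as new variables $n_\beta$ and the quotients $n_\beta^{-1}n_\alpha$, $\alpha\neq\beta$; this preserves the product of the Haar measures. When the quotients are fixed, $\bar h_\omega$ ranges over bounded left translates of a single map $\bar h_{\omega_0}$. Integrating first with respect to $n_\beta$ gives (iii).
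\end{proof}

We write $t(x)$ for the second coordinate of $x\in X$. By (iii), each point $x\in Z$ is at uniformly bounded distance from $(h_\omega(x),t(x))$.

\begin{prop}\label{push}
Let $u$ be an $a$-potential, and let $0\leq i\leq n-1$ satisfy $a+i<Q$. There are constants $C,\varepsilon>0$ such that, for every finite subcomplex $Z\subset\mathcal Z$, the following holds with positive probability: for all $x$ in the $i$-skeleton of $Z$ and all $s\geq0$,
\begin{equation}\label{decay}
u\big(h_\omega(x),\,t(x)+s\big)\leq Ce^{-\varepsilon s}u(x).
\end{equation}
\end{prop}

\begin{proof}
Let $\sigma$ be a simplex of dimension at most $i$ with a vertex $\beta$, and put
$$
\Theta_\sigma=\sup_{x\in\sigma}\ \sup_{s\geq0}\ e^{\varepsilon s}\,u\big(h_\omega(x),t(x)+s\big)/u(x).
$$
The set $\bar h_\omega(\sigma)$ lies in boundedly many horizontal planes of dimension at most $i$. So Lemma \ref{approx}(iii), Lemma \ref{mean} for $u\circ g_\beta$ and \eqref{p1} give $\mathbb E\,\Theta_\sigma\leq C_1$, with $C_1$ independent of $\sigma$ and $Z$. The event $\{\Theta_\sigma>C\}$ thus has probability at most $C_1/C$. By Lemma \ref{approx}(ii), it is independent of the family of events attached to the simplices disjoint from $\sigma$. The number of simplices meeting $\sigma$ is bounded by a constant $C_2$.

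The Lov\'asz local lemma \cite[Ch.~5]{as} applies to finitely many events of probability at most $1/(4C_2)$, each of which is independent of all but at most $C_2$ of the events. It states that with positive probability none of them occurs. So we may take $C=4C_1C_2$.
\end{proof}

\begin{cor}\label{conn}
Under the same assumptions, there are $C\geq1$ and $\varepsilon>0$ such that:

(i) every continuous map $f$ from a compact polyhedron of dimension at most $i$ to $X$ is the initial map of a homotopy $(f_s)_{s\geq0}$ with $u\circ f_s\leq Ce^{-\varepsilon s}\,u\circ f$;

(ii) for every $r>0$ the set $\{u<r\}$ is nonempty, and each of its reduced integral cycles of dimension at most $i-1$ bounds in $\{u<Cr\}$.
\end{cor}

\begin{proof}
For (i), deform $f$ into the $i$-skeleton of $\mathcal Z$ by simplicial approximation. Then move each point $x$ of the image to $(h_\omega(x),t(x))$ along a geodesic. These two homotopies move points by a bounded amount, so they multiply $u$ by a bounded factor. Finally increase $t$ and apply \eqref{decay}.

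For (ii), nonemptiness is the case of a point in (i). A reduced cycle of $\{u<r\}$ bounds a chain in $X$, to which we apply (i). For large $s$ the deformed chain lies in $\{u<r\}$, and the trace of its boundary lies in $\{u<Cr\}$.
\end{proof}

\section{Proof of Theorem \ref{main}}

We have already dealt with $j=0$, so we assume $1\leq j\leq n-1$. We may also assume $\delta\leq Q-j$. Let $K$ be given by Lemma \ref{cycle}, and let $u$ be the potential \eqref{u} for an exponent $a$ with $\max(\delta,Q/2)<a<Q-j+1$. Both parts of the proof start from the following lemma.

\begin{lemma}\label{linked}
For every $r$ with $0<r\leq\inf_Ku$, the set $\{u<r\}\subset X$ contains a reduced integral $(j-1)$-cycle which does not bound in $X-\tilde K$.
\end{lemma}

\begin{proof}
Suppose that this fails for some $r$. Take $C$ from Corollary \ref{conn} with $i=j-1$. Put $U_l=\{u<C^{l-j+1}r\}$ for $0\leq l\leq j-1$, and $U_j=X-\tilde K$. These form an increasing sequence of nonempty $\Gamma$-invariant sets. For $1\leq l\leq j$, every reduced $(l-1)$-cycle of $U_{l-1}$ bounds in $U_l$.

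The group $\Gamma$ permutes the singular simplices of $X$ freely. So we can define, by induction on $l\leq j$, an equivariant chain map $f$ which sends $l$-simplices to chains of $U_l$, sends points to points, and is the identity on the simplices of $U_0$. As $X$ is contractible, a second induction gives an equivariant operator $S$ of degree one, vanishing on the simplices of $U_0$, with $\operatorname{id}-f=\partial S+S\partial$ in degrees at most $j$.

Represent $\kappa$ by an equivariant $V$-valued $j$-cocycle on $X$ which vanishes on $X-\tilde K$. Then $\kappa\circ f=0$, so $\kappa=(\kappa\circ S)\circ\partial$, and $\kappa\circ S$ vanishes on $U_0$. Let $K'$ be the union of the closed simplices of $M$ which are not contained in $U_0/\Gamma$. We have shown that $\kappa$ vanishes in $H^j(M,M-K';V)$. But $u$ is bounded below on $K'$, so $K'-\thin$ is compact by Lemma \ref{pot}. This contradicts Lemma \ref{cycle}(ii).
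\end{proof}

\subsection{Proof of the inequality}

If $\delta<Q-j$, we can choose $a<Q-j$, because $Q-j>Q/2$. Corollary \ref{conn}(ii) with $i=j$ shows that every reduced $(j-1)$-cycle of $\{u<r\}$ bounds in $\{u<Cr\}$. For small $r$ the latter set is disjoint from $\tilde K$. This contradicts Lemma \ref{linked}. \qed

\subsection{Proof of the equality case}

We assume from now on that $\delta=Q-j$, and we take $a=\delta+1/2$. The group $\Gamma$ is nonelementary, since elementary groups have no relative homology in degree $k$. The argument is divided as follows.

\medskip\noindent
{\bf Step 1:} Many horizontal simplices are essential.

\noindent
{\bf Step 2:} A measure of dimension $\delta$.

\noindent
{\bf Step 3:} $\Gamma$ is geometrically finite.

\noindent
{\bf Step 4:} Almost every real $j$-sphere contains at most two limit points.

\noindent
{\bf Step 5:} $\Gamma$ is not Zariski dense.

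\noindent
{\bf Step 6:} Conclusion.

\bigskip\noindent
{\bf Step 1: Many horizontal simplices are essential.}

\medskip
Let $p\in\partial X$ be arbitrary. Let $E$ be a compact convex polytope of dimension $j$ in a horizontal $j$-plane. We say that $E$ is \emph{admissible} if $\partial E\times[T,\infty)$ is disjoint from $\tilde K$ for some $T$. We say that $E$ is \emph{essential} if, moreover, $\partial E\times\{T\}$ is nonzero in $\tilde H_{j-1}(X-\tilde K;\Z)$. This does not depend on $T$.

Since $a+j-1<Q$ and $\inf_Ku>0$, Lemma \ref{mean} has the following consequence. If $\Sigma$ is a bounded subset of a horizontal plane of dimension at most $j-1$, then
\begin{equation}\label{miss}
\text{for almost every $m\in N$, $\ m\Sigma\times[T,\infty)$ misses $\tilde K$ for some $T$.}
\end{equation}

\begin{prop}\label{ess}
For every $p\in\partial X$ there is an affine $j$-simplex $\Delta$ in a horizontal $j$-plane such that $m\Delta$ is essential for a set of $m\in N$ of positive measure.
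\end{prop}

\begin{proof}
By Lemma \ref{linked} and simplicial approximation, there are reduced simplicial $(j-1)$-cycles $y$ of $\mathcal Z$ which do not bound in $X-\tilde K$ and on which $u$ is as small as we wish. Write $y$ as the boundary of a $j$-chain of a finite subcomplex $Z\subset\mathcal Z$.

Apply Proposition \ref{push} with $i=j-1$. Its constant does not depend on $Z$. So if $u$ is small enough on $y$, then with positive probability the deformation of $y$ used in Corollary \ref{conn} avoids $\tilde K$. In this case $h_\omega(y)\times\{T\}$ is homologous to $y$ in $X-\tilde K$ for all large $T$.

The cycle $h_\omega(y)$ is an integral combination of the boundaries of the affine simplices $h_\omega(\sigma')$, where $\sigma'$ runs over the $j$-simplices of the barycentric subdivision of $Z$. By \eqref{miss} and Lemma \ref{approx}(iii), almost surely the nondegenerate ones are admissible, and the degenerate ones miss $\tilde K$ when placed at a large height $T$. So for some $\sigma'$, the simplex $h_\omega(\sigma')$ is essential with positive probability. We conclude by applying Lemma \ref{approx}(iii) to the indicator function of this event.
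\end{proof}

\bigskip\noindent
{\bf Step 2: A measure of dimension $\delta$.}

\begin{prop}\label{frost}
There is a nonzero finite measure $\nu$ on $N$, with compact support, such that for all $\xi\in N$ and $t\geq0$,
\begin{equation}\label{star}
\nu\big(B(\xi,5e^{-t})\big)\leq Ce^{-\delta t}\min\{1,\,u(\xi,t)\}.
\end{equation}
\end{prop}

\begin{proof}
Identify the plane of $\Delta$ isometrically with $\R^j$. A \emph{cell of level $l$} is a $j$-dimensional intersection of $\Delta$ with a closed dyadic cube of side $2^{-l}$. There are at most $C2^{jl}$ of them, and the boundary of each lies in at most $3j+1$ horizontal $(j-1)$-planes.

By Proposition \ref{ess} and \eqref{miss}, there is a bounded Borel set $\mathcal E\subset N$ of positive measure such that, for $m\in\mathcal E$, the simplex $m\Delta$ is essential and $mE$ is admissible for every cell $E$. When an essential polytope is subdivided into admissible ones, one of the pieces is essential. Choosing each time the first such piece in a fixed order, we obtain cells $E_0\supset E_1\supset\cdots$ of levels $0,1,\dots$ for which all the $mE_l$ are essential. Let $\theta(m)$ be the common point of the $mE_l$. The map $\theta$ is Borel. We define $\nu$ as the image under $\theta$ of the Haar measure of $\mathcal E$.

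Fix $\xi$ and $t$, and a level $l$ with $2^{-l}\leq e^{-t}<2^{1-l}$. For a cell $E$ of level $l$, let $\mathcal E_E$ be the set of $m\in N$ such that $mE$ is essential and meets $B(\xi,5e^{-t})$. These sets cover $\theta^{-1}(B(\xi,5e^{-t}))$. Since $\delta=Q-j$, it suffices to bound the measure of each of them by $Ce^{-Qt}\min\{1,u(\xi,t)\}$.

Pick $\eta\in E$ and write $m=\xi m'\eta^{-1}$. For $m\in\mathcal E_E$ we have $m'\in B(e,Ce^{-t})$, which gives the bound $Ce^{-Qt}$. So we may assume that $u(\xi,t)$ is smaller than a suitable constant. By \eqref{p1}, the set $mE\times\{t\}$ then misses $\tilde K$. As $mE$ is essential, $m\partial E\times[t,\infty)$ must meet $\tilde K$, so the supremum of $u$ on this set is at least $\inf_Ku$. Let $g\in NA$ send $o$ to $(\xi,t)$. Apply Lemma \ref{mean} to $u\circ g$ and to the faces of $D_{-t}(\eta^{-1}E)$. By Markov's inequality, the possible elements $D_{-t}m'$ form a set of measure at most $Cu(\xi,t)$. The elements $m'$ therefore form a set of measure at most $Ce^{-Qt}u(\xi,t)$.
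\end{proof}

\bigskip\noindent
{\bf Step 3: $\Gamma$ is geometrically finite.}

\medskip
Let $\mu_x=e^{-\delta b_\eta(x)}\mu$, $x\in X$, be a Patterson--Sullivan density of $\Gamma$. It is equivariant and its support is $\Lambda$. The total mass $\varphi(x)=\mu_x(\partial X)$ is a $\Gamma$-invariant $\delta$-potential, by Lemma \ref{examples}. Put $D(x)=\dist(x,\tilde K)$.

\begin{lemma}\label{compare}
We have $\inf_K\varphi>0$ and $u\leq Ce^{-D/2}\varphi$.
\end{lemma}

\begin{proof}
For the first assertion it suffices to bound $\varphi$ from below on the rays of Lemma \ref{cycle}(i). For this purpose only, we use coordinates centered at the fixed point of the corresponding group $P$. Let $x=(e,-s)$ with $s\geq0$, and let $E\subset N$ be a compact set with $\mu(E)>0$. The translates $\pi E$, $\pi\in P$, overlap boundedly, so
$$
\varphi(x)\geq c\sum_{\pi\in P}\mu_x(\pi^{-1}E)=c\sum_{\pi\in P}\mu_{\pi x}(E).
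$$
By (H2), each term with $\rho(e,\pi e)\leq e^s$ is at least $ce^{-\delta s}$. By Lemma \ref{bigcusp} there are at least $ce^{\delta s}$ such terms. Hence $\varphi(x)\geq c$.

It follows that $\varphi\geq c$ on $\tilde K_1$. By \eqref{p2} for $\varphi$, and since $a=\delta+1/2$,
$$
u(x)\leq C\int_{\dist(x,y)\geq D(x)-1}e^{-a\dist(x,y)}\varphi(y)\,dy\leq Ce^{-D(x)/2}\varphi(x).
$$
This is the second assertion.
\end{proof}

\begin{lemma}\label{bounded}
For $\nu$-almost every $\xi$, the function $t\mapsto D(\xi,t)$ is bounded on $[0,\infty)$, and $\limsup_{r\to0}r^{-\delta}\mu(B(\xi,r))>0$.
\end{lemma}

\begin{proof}
Splitting $\partial X$ into annuli around $\xi$ and using (H2), we obtain, for $\xi$ in the support of $\nu$ and every integer $t\geq0$,
\begin{equation}\label{annuli}
\varphi(\xi,t)\leq Ce^{-\delta t}+C\sum_{i=0}^te^{-\delta(t-i)}\,e^{\delta i}\mu\big(B(\xi,e^{-i})\big).
\end{equation}

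Let $\mu'$ be any finite measure on $N$. By the $5r$-covering lemma, the set of $\xi$ such that $\mu'(B(\xi,r))>\lambda\,\nu(B(\xi,5r))$ for some $r\leq1$ has $\nu$-measure at most $\mu'(N)/\lambda$. Apply this to the sum of $\mu$ and of the Haar measure of a large ball. For $\nu$-almost every $\xi$ we find a constant $C_\xi$ with
\begin{equation}\label{maximal}
\mu(B(\xi,r))+r^Q\leq C_\xi\,\nu(B(\xi,5r))\qquad\text{for all }r\leq1 .
\end{equation}
Fix such a point in the support of $\nu$, and allow the constants to depend on it. For integers $t\geq0$ put
$$
\phi(t)=e^{\delta t}\nu\big(B(\xi,5e^{-t})\big),\qquad\psi(t)=\sum_{i=0}^te^{-\delta(t-i)}\phi(i).
$$
From \eqref{star}, \eqref{annuli} and \eqref{maximal} we get
\begin{equation}\label{psi}
ce^{-jt}\leq\psi(t)\leq C,\qquad\varphi(\xi,t)\leq C\psi(t).
\end{equation}
Then \eqref{star} and Lemma \ref{compare} give $\phi(t)\leq Ce^{-D(\xi,t)/2}\psi(t)$. So there is $D_0$ such that $\phi(t)\leq\psi(t)/2$ whenever $D(\xi,t)>D_0$. Since $\psi(t)=\phi(t)+e^{-\delta}\psi(t-1)$, we obtain for $t\geq1$
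$$
D(\xi,t)>D_0\quad\Longrightarrow\quad\psi(t)\leq2e^{-\delta}\psi(t-1).
$$
We have $2e^{-\delta}<e^{-j}$, because $\delta-j\geq2$. By the lower bound in \eqref{psi}, there are therefore infinitely many integers $t$ with $D(\xi,t)\leq D_0$. At each of them $\psi(t)\geq c$, by Lemma \ref{compare}, \eqref{p1} and \eqref{psi}. Between two of them $\psi$ decreases geometrically from a value at most $C$. Just before the second one we have $D\leq D_0+1$, so $\psi\geq c$ there too. Hence the gaps between these integers are bounded, and so is $D(\xi,t)$.

Consequently $\varphi(\xi,t)\geq c$ for all $t\geq0$. By \eqref{annuli}, the sequence $e^{\delta i}\mu(B(\xi,e^{-i}))$ cannot tend to $0$.
\end{proof}

\begin{prop}\label{gf}
The function $D$ is bounded on the convex hull of $\Lambda$. In particular $\Gamma$ is geometrically finite, the $1$-neighbourhood of its convex core has finite volume, and $\varphi$ is bounded below on the convex hull by a positive constant.
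\end{prop}

\begin{proof}
Let $\mathcal B$ be the set of conical limit points $\xi\in N$ for which $D(\xi,t)$ is bounded on $[0,\infty)$. By Lemma \ref{cycle}(i), a ray of $M$ which stays within bounded distance of $K$ either returns to a compact set at arbitrarily large times, or eventually stays in a cusp. In the second case it ends at a parabolic point. There are countably many of these, and $\nu$ has no atom by \eqref{star}. So $\mathcal B$ has full $\nu$-measure.

We claim that $\mu(\mathcal B)>0$. By Lemma \ref{bounded} there is a subset $\mathcal B'\subset\mathcal B$ with $\nu(\mathcal B')>0$ on which $\limsup r^{-\delta}\mu(B(\xi,r))>c$. Let $O$ be an open set containing $\mathcal B'$. The $5r$-covering lemma gives disjoint balls $B(\xi_l,r_l)\subset O$, of $\mu$-measure at least $cr_l^\delta$, such that the balls $B(\xi_l,5r_l)$ cover $\mathcal B'$. By \eqref{star}, $\nu(\mathcal B')\leq C\sum r_l^\delta\leq C\mu(O)$. The claim follows.

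By the Hopf--Tsuji--Sullivan theorem \cite[Th.~1.7]{ro}, if the conical limit set has positive $\mu$-measure, then the geodesic flow is conservative and ergodic for the Bowen--Margulis--Sullivan measure. The support of this measure consists of the geodesics with both ends in $\Lambda$. So for $\mu$-almost every $\xi$, the projection to $M$ of a ray ending at $\xi$ accumulates on every point of these geodesics. Taking such a point $\xi$ in $\mathcal B$, we see that $D$ is bounded on their union. The convex hull lies within bounded distance of this union, so $D$ is bounded on it.

By Lemma \ref{cycle}(i) the thick part of the convex core is compact, which is geometric finiteness \cite{bow}. The other assertions follow from Lemmas \ref{cycle}(i) and \ref{compare}.
\end{proof}

\bigskip\noindent
{\bf Step 4: Almost every real $j$-sphere contains at most two limit points.}

\begin{lemma}\label{finite}
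Let $p\in\partial X$ be arbitrary, and let $\Sigma$ be a bounded subset of a horizontal $i$-plane. For almost every $m\in N$, the set $m\Sigma\cap\Lambda$ is empty if $i<j$, and finite if $i=j$.
\end{lemma}

\begin{proof}
Let $\Lambda'$ be a bounded subset of $\Lambda\cap N$. The points $(\xi,t)$ with $\xi\in\Lambda'$ and $t\geq0$ are at bounded distance from the convex hull, so $\varphi\geq c$ there. They lie in the ball of radius $t+C$ around $o$. By \eqref{p2} and (H1), an $e^{-t}$-separated subset of $\Lambda'$ has at most $Ce^{\delta t}$ points. So $\Lambda'$ is covered by $Ce^{\delta t}$ balls of radius $e^{-t}$.

The set $\Sigma$ is covered by $Ce^{it}$ such balls. Hence the elements $m$ for which $m\Sigma$ meets a given ball of radius $e^{-t}$ have measure at most $Ce^{(i-Q)t}$. The number of balls of the covering of $\Lambda'$ met by $m\Sigma$ thus has integral at most $Ce^{(i-j)t}$. Let $t\to\infty$ and apply Fatou's lemma.
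\end{proof}

Fix a real $j$-sphere $S_0$, two points $e^-,e^+\in S_0$ and a point $x_0$ of the geodesic joining them.

\begin{prop}\label{two}
For almost every $g\in G$, the set $gS_0\cap\Lambda$ has at most two points.
\end{prop}

\begin{proof}
By Lemma \ref{finite} with $i=0$, we have $ge^-\notin\Lambda$ for almost every $g$. For such an element take $p=ge^-$. Then $\Lambda$ is bounded in $N$, and $mgS_0\cap\Lambda$ is finite for almost every $m\in N$. The elements $mg$ form a left coset of the Heisenberg group fixing $e^-$. By Fubini's theorem, $gS_0\cap\Lambda$ is finite for almost every $g$.

Let $\mathcal T$ be the set of $g$ with $3\leq\#(gS_0\cap\Lambda)<\infty$. Let $L$ be the stabilizer of $S_0$. It is unimodular, and it acts properly and transitively on the subspace bounded by $S_0$. The set $\mathcal T$ is invariant under $\Gamma$ on the left and $L$ on the right.

Put $F_0(g)=1$ if $g\in\mathcal T$ and $gx_0$ is within distance $1$ of the center of an ideal triangle with vertices in $gS_0\cap\Lambda$, and $F_0(g)=0$ otherwise. For $g\in\mathcal T$ the integral $\int_LF_0(g\ell)d\ell$ is positive and finite. Dividing by it, we obtain a function $F\geq0$ on $\Gamma\backslash G$ such that $\int_LF(g\ell)d\ell$ is the indicator function of $\mathcal T$.

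Put $\chi(g)=1$ if $gx_0$ is within distance $1$ of the convex hull, and $\chi(g)=0$ otherwise. By Proposition \ref{gf}, $\chi$ is integrable on $\Gamma\backslash G$. Therefore
$$
\int_{\Gamma\backslash G}F(g)\int_L\chi(g\ell^{-1})\,d\ell\,dg=\int_{\Gamma\backslash G}\chi(g)\int_LF(g\ell)\,d\ell\,dg<\infty .
$$
For $g\in\mathcal T$, the subspace bounded by $gS_0$ contains a complete geodesic of the convex hull, so the inner integral on the left is infinite. Thus $F=0$ almost everywhere, and $\mathcal T$ has measure zero.
\end{proof}

\bigskip\noindent
{\bf Step 5: $\Gamma$ is not Zariski dense.}

\medskip
Suppose that $\Gamma$ is Zariski dense in $G$. Let $(a_t)$ be the group of transvections along the geodesic from $e^-$ to $e^+$. It preserves $S_0$. Since $\Gamma$ is geometrically finite, its Bowen--Margulis--Sullivan measure is finite \cite{ci}. D.~Winter \cite{wi} proved that, for a Zariski dense group with this property, the right action of $(a_t)$ on $\Gamma\backslash G$ is mixing for the lift of this measure. The support of the lift is
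$$\mathcal R=\{\Gamma g\ :\ ge^-\in\Lambda,\ ge^+\in\Lambda\}.$$
So there is $h_0\in G$ such that $\Gamma h_0a_t$ accumulates on every point of $\mathcal R$ as $t\to+\infty$, and such that $p:=h_0e^+$ belongs to $\Lambda$. We use coordinates centered at this point $p$.

Every $h\in G$ with $he^+\in\Gamma p$ has the same accumulation property. Indeed, $\Gamma ha_t$ is asymptotic to $\Gamma h_0a_{t+s}q$, where $s\in\R$ and $q$ fixes pointwise the geodesic from $e^-$ to $e^+$, and we have $\mathcal Rq=\mathcal R$.

Let $\Omega=\partial X-\Lambda\subset N$. By Proposition \ref{ess} and Lemma \ref{finite}, there is an essential simplex $E$ with $\partial E\subset\Omega$. The set $\tilde K$ lies within bounded distance of the convex hull, so it accumulates only on $\Lambda$. If $\partial E$ bounded a chain of $\Omega$, this chain would miss $\tilde K$ when placed at a large height $T$. Hence
\begin{equation}\label{link}
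[\partial E]\neq0\quad\text{in }\tilde H_{j-1}(\Omega;\Z).
\end{equation}
In particular $E$ contains a point $\xi_0\in\Lambda$.

\begin{lemma}\label{three}
Some real $j$-sphere contains $p$ and two other points of $\Lambda$.
\end{lemma}

\begin{proof}
The affine subspace $\xi_0\cdot\F^{n-1}$ of $N$ is the union of the horizontal lines through $\xi_0$, so it contains $E$. With $\xi_0$ removed, it is homotopy equivalent to a sphere of dimension $d(n-1)-1>j-1$. So $\partial E$ bounds in it. By \eqref{link}, it contains a point $\xi_1\neq\xi_0$ of $\Lambda$. The horizontal line through $\xi_0$ and $\xi_1$ lies in a horizontal $j$-plane, since $j\leq n-1$.
\end{proof}

We say that a real $j$-sphere $S$ \emph{meets $\Lambda$ stably} in an open set $O\subset\partial X$ if $gS\cap\Lambda\cap O\neq\emptyset$ for all $g$ in a neighbourhood of the identity. This is an open condition on $S$.

\begin{lemma}\label{stable}
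A real $j$-sphere $S$ through a point $p'\in\Gamma p$ meets $\Lambda$ stably in every open neighbourhood $O$ of $p'$.
\end{lemma}

\begin{proof}
Choose $g_0\in G$ such that $g_0S_0\supset E$, $g_0e^-=p$ and $g_0e^+=\xi_0$. Then $E_0=g_0^{-1}E$ is a compact subset of $S_0-\{e^-\}$. Let $W$ be the set of $g\in G$ such that $g\partial E_0$ lies in $\Omega$ and does not bound there. It is open and invariant under $\Gamma$. It contains $g_0$ by \eqref{link}, and $\Gamma g_0\in\mathcal R$. For every $g\in W$, the set $gE_0$ meets $\Lambda$.

Write $S=hS_0$ with $he^+=p'$. Then $ha_t\in W$ for arbitrarily large $t$, and $ha_tE_0$ converges to $p'$. Fix $t$ with $ha_t\in W$ and $ha_tE_0\subset O$. For $g$ near the identity we still have $gha_t\in W$ and $gha_tE_0\subset O$. The set $gha_tE_0$ is contained in $gS$ and meets $\Lambda$.
\end{proof}

Let $S$ be the sphere of Lemma \ref{three}, through $p$, $\xi_0$ and $\xi_1$. Choose disjoint open neighbourhoods $O$, $O_0$, $O_1$ of these points. By Lemma \ref{stable}, $S$ meets $\Lambda$ stably in $O$. The orbit $\Gamma p$ is dense in $\Lambda$, and $G$ is transitive on pairs of distinct points of $\partial X$. So there are elements $g$ arbitrarily close to the identity with $g\xi_0\in\Gamma p\cap O_0$ and $g\xi_1\in\Gamma p\cap O_1$. The sphere $gS$ still meets $\Lambda$ stably in $O$. By Lemma \ref{stable} it also does so in $O_0$ and in $O_1$. Thus all real $j$-spheres close to $gS$ contain three limit points. This contradicts Proposition \ref{two}.

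\bigskip\noindent
{\bf Step 6: Conclusion.}

\medskip
Let $Y\subset X$ be a nonempty $\Gamma$-invariant complete totally geodesic submanifold of smallest dimension. The action on $Y$ is free and proper, with the same critical exponent and the same parabolic subgroups. Since $H_k(\Gamma,\Par;V)$ can be computed in $Y/\Gamma$, we have $\dim Y\geq k>(d-1)n$. By the classification of totally geodesic submanifolds \cite{cg}, $Y$ is a subspace $\Hyp^m_\F$ with $m\geq2$.

Consider the Zariski closure of $\Gamma$ in the identity component of the isometry group of $Y$. It fixes no point at infinity, so it is reductive. By the Karpelevich--Mostow theorem it has a totally geodesic orbit, which is $Y$ by minimality. A reductive subgroup which is transitive on $Y$ contains all the transvections. So $\Gamma$ is Zariski dense.

As $k>(d-1)m$ and $\delta=k+d-2$, the previous steps apply to $Y$ in place of $X$, unless $dm-k=0$. By Step 5 we must have $k=dm$. We saw in Section \ref{s2} that $Y/\Gamma$ then has finite volume. Conversely, a lattice of $\Hyp^m_\F$ has critical exponent $dm+d-2$. \qed

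\section{Proof of Theorem \ref{cd} and of Corollaries \ref{limit} and \ref{complex}}

\begin{proof}[Proof of Theorem \ref{cd}]
Let $k=\operatorname{cd}(\Gamma)=dn-j$, and suppose that $\delta<Q-j$. Let $u$ be the potential \eqref{u} of a point of $M$, with $a<Q-j$. We show that $H^k(M;V)=0$ for every $V$, which is a contradiction.

The thin part consists of tubes, so every class of $H^k(M;V)$ is represented by a simplicial cocycle vanishing on the closed simplices contained in $\thin$. The dual locally finite $j$-cycle is carried by a $j$-dimensional subcomplex $Z$ of the barycentric subdivision, which lies within bounded distance of $M-\thin$. By Lemma \ref{pot}, $u$ tends to $0$ at infinity in $Z$. It suffices to extend the inclusion of $Z$ to a proper map $Z\times[0,\infty)\to M$, since the cycle then bounds a locally finite chain.

Let $C$ be the constant of Corollary \ref{conn} for $i=j$. We claim that, for every continuous map $f:Z\to M$ and every $r>0$, there is a homotopy $H:Z\times[0,1]\to M$ starting at $f$ such that each $l$-simplex $\sigma$ satisfies
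$$
u\circ H\leq C^{l+1}\sup_{f(\sigma)}u\ \text{ on }\sigma\times[0,1],\qquad u\circ H\leq C^{l+1}r\ \text{ on }\sigma\times\{1\}.
$$
We argue by induction on $l$. The map $H$ is already defined on the $l$-disc $A=\sigma\times\{0\}\cup\partial\sigma\times[0,1]$. Lift it to $X$ and apply Corollary \ref{conn}(i) up to a time $T>0$ at which $u\leq r$. There is a homeomorphism from $\sigma\times[0,1]$ to $A\times[0,T]$ which identifies $A$ with $A\times\{0\}$ and sends $\sigma\times\{1\}$ to $A\times\{T\}\cup\partial A\times[0,T]$. Composing with it and projecting to $M$ proves the claim.

Apply the claim repeatedly, with $r=1,\frac12,\frac13,\dots$, starting from the inclusion, and concatenate the homotopies. Put $C'=C^{j+1}$. On $\sigma\times[q,q+1]$, the resulting map satisfies $u\leq C'^{\,q+1}\sup_\sigma u$, and also $u\leq C'^{\,2}/q$ if $q\geq1$. So $u$ exceeds a given positive number on only finitely many of these cells. As $u$ is bounded below on compact sets, the map is proper.
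\end{proof}

\begin{proof}[Proof of Corollary \ref{limit}]
By Selberg's lemma we may assume that the group $\Gamma$ is torsion-free. It is a hyperbolic group with boundary $\Lambda$. By \cite{bm}, its homological and cohomological dimensions are both equal to $k=\dim_{\mathrm{top}}\Lambda+1$. Moreover $\dim_H\Lambda=\delta(\Gamma)$ by \cite{co}. We apply Theorem \ref{main}, and note that $\partial\Hyp^m_\F$ has topological dimension $dm-1$ and Hausdorff dimension $dm+d-2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{complex}]
Let $\Gamma$ be the lattice. The action gives a spectral sequence converging to $H_*(\Gamma;\Z)$, see \cite[VII.7]{br}. Its term $E^1_{iq}$ is the sum of the groups $H_q(\Gamma_\sigma;\Z_\sigma)$ over the orbits of $i$-cells $\sigma$, where $\Z_\sigma$ is the orientation module. Since $H_{dn}(\Gamma;\Z)\neq0$, there is a cell $\sigma$ with $H_k(\Gamma_\sigma;\Z_\sigma)\neq0$ for $k=dn-\dim\sigma>(d-1)n$. The group $\Gamma_\sigma$ has no parabolic element, and Theorem \ref{main} applies to it.
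\end{proof}

\end{document}
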